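\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fp}{\operatorname{fp}}
\newcommand{\CS}{\operatorname{CS}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\title[Isolated singularities of Levi-flat hypersurfaces]
{Isolated singularities of Levi-flat hypersurfaces and the Levi-flat Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

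\begin{abstract}
Let $H$ be a closed real-analytic Levi-flat hypersurface in a punctured ball
of $\C^{n+1}$, $n>1$, accumulating at the puncture. With no further
assumption, we show that near the puncture $H$ is given by $\Im f=0$ for a
holomorphic function $f$. We deduce that the solution of the Levi-flat
Plateau problem, for real-analytic nowhere minimal data in a strictly
pseudoconvex boundary, has finitely many singular points, all of this form.
The critical case is $\C^3$, where the special case of cones is the
nonexistence of real-analytic Levi-flat hypersurfaces in the projective plane.
The proof rests on the subharmonicity of a renormalized Liouville action.
\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\C^{n+1}$, $n>1$, be a compact real submanifold of codimension
two. The Levi-flat Plateau problem has two parts:
\emph{Does $M$ bound a Levi-flat hypersurface, and what singularities can that
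hypersurface have?} For existence, $M$ must be nonminimal at its CR points.
As for singularities, the basic example is
\begin{equation}\label{eq:model}
\{\Im f=0\},\qquad f \text{ holomorphic},\quad f(0)=0,\quad
df\neq0 \text{ outside the origin}.
\end{equation}
We show that in the real-analytic category there are no other isolated
singularities, and that no others occur in the Plateau problem for a strictly
pseudoconvex boundary.

In $\C^2$ the Plateau problem was solved for classes of spheres by
Bedford--Gaveau~\cite{BG} and Bedford--Klingenberg~\cite{BK}. In higher
dimensions, Dolbeault--Tomassini--Zaitsev~\cite{DTZ} found a possibly singular
solution when the CR singularities of $M$ are flat and elliptic, and
Dolbeault~\cite{Dol} allowed certain hyperbolic points.
Lebl--Noell--Ravisankar~\cite{LNR,LNR2} treated CR images of boundaries in
$\C^n\times\R$ by extending CR functions. Fang--Huang--Yin--Zhou~\cite{FHYZ}
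obtained smooth solutions when there are two elliptic points. In these
higher dimensional results the CR orbits are compact, and can be filled one at
a time as in Harvey--Lawson~\cite{HL}. In general they are not compact, and
infinitely many leaves of a solution could conceivably run into one point.

Singular Levi-flat hypersurfaces were studied by Burns--Gong~\cite{BuG} and
Cerveau--Lins Neto~\cite{CL}, among others, under the assumption that the
hypersurface is a real-analytic subvariety at the singular point. This is not
known in advance for a solution of the Plateau problem. Our main theorem
assumes nothing at that point.

\begin{thm}\label{thm:local}
Let $B\subset\C^{n+1}$, $n>1$, be a ball centered at $0$, and let $H$ be a
closed nonsingular real-analytic Levi-flat hypersurface in
$B\setminus\{0\}$ with $0\in\overline H$. Then near the origin $\overline H$
is of the form \eqref{eq:model}.
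\end{thm}

The global statement is the following. It has no hypothesis on the CR
singularities, the CR orbits, or the topology of $M$.

\begin{thm}\label{thm:global}
Let $\Omega\subset\C^{n+1}$, $n>1$, be a bounded strictly pseudoconvex domain
with smooth boundary. Let $M\subset\partial\Omega$ be a compact real-analytic
submanifold of dimension $2n$ that is nonminimal at its CR points. Then there
is a unique compact set $H\subset\overline\Omega$ without isolated points,
with $H\cap\partial\Omega=M$, which outside a finite subset of $\Omega$ is an
embedded real-analytic Levi-flat hypersurface with boundary $M$. Near each
point of the finite set, $H$ is of the form \eqref{eq:model}.
\end{thm}

The essential case of both theorems is $\C^3$. Its difficulty is visible
already for cones.

\begin{cor}\label{cor:cone}
There is no closed nonsingular real-analytic Levi-flat hypersurface in
$\C\mathbb P^2$.
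\end{cor}

Indeed, the cone over such a hypersurface would be of the form
\eqref{eq:model}. The function $f$ would be real, hence zero, on each complex
line of the cone, and these lines fill a real hypersurface. In dimension at
least three the nonexistence is due to Lins Neto~\cite{LN}, and to
Siu~\cite{Siu} for smooth hypersurfaces. For the plane see
\cite[Problem 5.2]{DS}. Theorem~\ref{thm:local} removes the homogeneity from
this question, and with it the compact surface on which one could compute
characteristic classes.

Both theorems are derived from a statement about foliations.

\begin{thm}\label{thm:fol}
Let $\theta$ be an integrable holomorphic $1$-form on a ball $B\subset\C^3$
centered at $0$, with zero set of dimension at most one. Let $H$ be a closed
real-analytic hypersurface in $B\setminus\{0\}$ with $0\in\overline H$.
Suppose $\theta$ has no zeros on $H$, and $H$ is a union of leaves. Then
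$\theta$ has no zeros in a punctured neighborhood of the origin.
\end{thm}

Malgrange's theorem~\cite{Mal} then provides a holomorphic first integral.
To prove Theorem~\ref{thm:fol}, we suppose that $\theta$ vanishes on a curve.
Discs close to this curve cut $H$ in small closed curves, and to each disc we
attach a renormalized Liouville action. The action is bounded above because it
is essentially subharmonic. On the other hand, a resolution of singularities
shows that it tends to infinity as the discs approach the curve. The
subharmonicity is a local form of the Bogomolov--Simpson inequality for Higgs
bundles~\cite{Sim}. The use of the Liouville action as a potential goes back
to Zograf--Takhtajan~\cite{ZT}.

The paper is arranged as follows. Section~\ref{sec:slice} gives examples and
reduces Theorem~\ref{thm:fol} to a two-dimensional slice.
Section~\ref{sec:action} defines the action and bounds it from above.
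Section~\ref{sec:divisor} describes the slice after resolution, and
section~\ref{sec:growth} finishes the proof of Theorem~\ref{thm:fol}.
Section~\ref{sec:away} fills $M$ away from the singularities of a foliation,
and section~\ref{sec:sing} proves Theorems \ref{thm:local}
and~\ref{thm:global}. Real-analyticity is used throughout, and we make no
claim about merely smooth hypersurfaces.

\section{Levi-flat hypersurfaces and their slices}\label{sec:slice}

Hypersurfaces are real-analytic and nonsingular unless stated otherwise. A
Levi-flat hypersurface is locally $\{\Im w=0\}$, where $w$ is holomorphic and
$dw\neq0$. The function $w$ is unique up to composition with a real power
series, so the Levi foliation extends to a holomorphic foliation of a
neighborhood.

\begin{example}
Theorem~\ref{thm:local} fails in $\C^2$. The leaves of
$\{\Im(z_1\bar z_2)=0\}$ all pass through the origin. For irrational
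$\alpha>0$, the set $\{|z_1|=|z_2|^\alpha\}$ is not even a subvariety there.
\end{example}

\begin{example}
Let $\Omega=\{(\log|z_1|)^2+(\log|z_2|)^2+|z_3|^2<1\}$ and
$M=\partial\Omega\cap\{|z_1|=|z_2|^\alpha\}$, with $\alpha$ irrational.
Theorem~\ref{thm:global} applies to $M$, although its CR orbits are not
compact.
\end{example}

Let $P=\{|x|<1,\ |y|<1\}\subset\C^2$.

\begin{lemma}\label{lem:max}
Let $h$ be a holomorphic map from a ball $B$ to $\C^k$, and let $H$ be a closed
Levi-flat hypersurface in $B\setminus h^{-1}(0)$. If
$\Phi\colon\overline P\to B$ is holomorphic and $\Phi(0)\in\overline H$, then
$\Phi(\partial P)$ meets $\overline H$.
\end{lemma}

\begin{proof}
Otherwise, after a small translation of $\Phi$, we may also assume
$\Phi(0)\in H$. The function $|x|^2+|y|^2+\log|h\circ\Phi|$ attains its maximum
on $\Phi^{-1}(\overline H)$ at an interior point mapped into $H$. The preimage
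of the leaf contains a complex curve through that point, which is impossible.
\end{proof}

Until the end of section~\ref{sec:growth} we assume the hypotheses of
Theorem~\ref{thm:fol}, and suppose for contradiction that $\theta$ vanishes on
a curve through the origin.

\begin{lemma}\label{lem:slice}
There are maps $\Phi_k\to\Phi_0$ into $B$, holomorphic near $\overline P$,
such that $\theta_k=\Phi_k^*\theta$ and $H_k=\Phi_k^{-1}(H)$ satisfy:
\begin{enumerate}[(i)]
\item $\Phi_0^{-1}(0)=\{0\}$, and $\theta_0$ is divisible by $x$ and has no
zeros with $x\ne0$;
\item $H_0\subset\{x\neq0,\ |y|<1/2\}$, and $H_0$ accumulates at the origin;
\item for $k\ge1$, $\Phi_k$ omits the origin and $\theta_k$ has no zeros on
$H_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrize a small branch of the curve by $\nu(y)$, $|y|\le1$, with
$\nu^{-1}(0)=\{0\}$. Set $\Phi_0=\nu(y)+x(e_0+e_1x+e_2y)$ with small generic
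$e_j\in\C^3$. At a point with $x\ne0$, the $1$-jet of $\Phi_0$ depends
submersively on the $e_j$. The jets that annihilate $\theta$ have complex
codimension two, so the zeros of $\theta_0$ with $x\neq0$ are isolated. Similarly
$\Phi_0\neq0$ there. After rescaling $x$ we have (i) and the first half of
(ii). The second half follows from Lemma~\ref{lem:max}, applied to small
bidiscs. Obtain $\Phi_k$ by adding small generic affine maps to $\Phi_0$. The
jets excluded in (iii) have real codimension at least five, so they are avoided.
\end{proof}

\section{The action}\label{sec:action}

Consider a holomorphic $1$-form $\theta$ and a real hypersurface $H$ in a
complex curve or surface. Assume that near each point of $H$ there is a
holomorphic function $w$ with
\[
H=\{Y=0\},\qquad Y=\Im w,\qquad dw=g\theta\neq0 .
\]
This holds for $(\theta_k,H_k)$, and for their restrictions to complex curves
transverse to $H_k$. For a real function $u$ defined off $H$, put
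\[
S(u)=e^u\,i\theta\wedge\bar\theta,\qquad
G(u)=\ddb u-S(u),\qquad
\cL(u)=i\partial u\wedge\db u+2S(u).
\]
The local model is $u_w=\log\bigl(|g|^2/2Y^2\bigr)$. It satisfies $G(u_w)=0$,
and $S(u_w)$ is the Poincar\'e form of the two half-planes. If $\chi$ is a real
power series with $\chi'\ne0$, Taylor expansion gives
\[
|\chi'(w)|^2/(\Im\chi(w))^2=Y^{-2}\bigl(1+O(Y^2)\bigr).
\]
Hence two models differ by $Y^2$ times a smooth function.

We call $u$ \emph{admissible} if it is smooth off $H$ and locally $v=u-u_w$
satisfies
\begin{equation}\label{eq:adm}
|\nabla^jv|\le C|Y|^{7/4-j},\qquad j=0,1,2 .
\end{equation}
The form $\cL(u_w)$ is a smooth form divided by $Y^2$. We extend it across $H$
by its finite part, denoted $\fp$, replacing $Y^{-j}$ by
$\frac12\bigl((Y+i0)^{-j}+(Y-i0)^{-j}\bigr)$. The finite part is independent of
the defining function, and commutes with derivatives and with multiplication
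by smooth functions. For admissible $u$, the difference
$\cL(u)-\cL(u_w)=O(|Y|^{-1/4})$ is integrable. Thus the current $\fp\cL(u)$ is
well defined.

On $\C^2$ write $\Delta=\partial_x\partial_{\bar x}+\partial_y\partial_{\bar y}$,
and let $|\theta|$ be the Euclidean norm of the coefficients of $\theta$.

\begin{lemma}\label{lem:psh}
If $u$ is admissible on an open subset of $\C^2$ and
\begin{equation}\label{eq:vortex}
\Delta u=e^u|\theta|^2\quad\text{off }H,
\end{equation}
then $\ddb\,\fp\cL(u)\geq0$.
\end{lemma}

\begin{proof}
Let $\tau=d\theta+\partial u\wedge\theta$. Off $H$ we have
\[
\ddb(i\partial u\wedge\db u)=-(\ddb u)^2,\qquad
\ddb S=\ddb u\wedge S+e^u\tau\wedge\bar\tau,\qquad S^2=0 .
\]
Therefore
\begin{equation}\label{eq:bog}
\ddb\cL(u)=-G(u)^2+2e^u\tau\wedge\bar\tau .
\end{equation}
For $u_w$ both $G$ and $\tau$ vanish, so $\ddb\,\fp\cL(u_w)=0$. Hence
\eqref{eq:bog} holds for the current $\fp\cL(u_w+v)$ whenever $v$ vanishes near
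$H$.

For general $v$, multiply $v$ by a cutoff function of $Y/\epsilon$. This
preserves \eqref{eq:adm} uniformly in $\epsilon$. As
$G=\ddb v-(e^v-1)S(u_w)$ and $\tau=\partial v\wedge\theta$, the right side of
\eqref{eq:bog} is $O(|Y|^{-1/2})$. By dominated convergence, \eqref{eq:bog}
holds for $\fp\cL(u)$. Finally, \eqref{eq:vortex} says that the real
$(1,1)$-form $G(u)$ has trace zero, so $G(u)^2\le0$.
\end{proof}

\begin{lemma}\label{lem:solve}
For $k\ge1$ there is an admissible solution $u_k$ of \eqref{eq:vortex} on $P$
for the pair $(\theta_k,H_k)$. For large $k$, the $u_k$ and their derivatives
are uniformly bounded on compact subsets of $P\setminus\overline{H_0}$, and
\eqref{eq:adm} holds uniformly near each point of $H_0\cap P$.
\end{lemma}

\begin{proof}
Patch positive local models on $B\setminus\{0\}$ by a partition of unity, and
pull back by $\Phi_k$. This gives $u^0\geq0$, smooth off $H_k$, with
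$u^0-u_w=O(Y^2)$. On a smoothly bounded $U\Subset P\setminus H_k$, solve
\eqref{eq:vortex} with $u=u^0$ on $\partial U$. This is possible since
$|z|^2-C$ is a subsolution and large constants are supersolutions. Here
$z=(x,y)$. In particular $u\ge-C$.

Let $z_0\in H_k$, and work on one side of $H_k$ in a small ball
$|z-z_0|<r$. With $\lambda=|dw|^2/2Y^2$, the function $v=u-u_w$ satisfies
$\Delta v=\lambda(e^v-1)$. For large $C$, the function
$-2\log(|Y|+|z-z_0|^2)-C$ is a subsolution of \eqref{eq:vortex}, and is less
than $u$ on the boundary. Also, $C-2\log(r^2-|z-z_0|^2)$ is a supersolution of
the equation for $v$. Letting $z_0$ vary, we get $|v|\le C$ near $H_k$.

Now $V=e^{|v|}-1$ is bounded and satisfies $\Delta V\ge\lambda V$ where $V>0$.
For $b=|Y|^{7/4}+|z-z_0|^2$ and small $r$,
\[
\Delta b=\tfrac{21}{32}\lambda|Y|^{7/4}+2\le\lambda b .
\]
So $V\le Cb$. Letting $z_0$ vary again gives $|v|\le C|Y|^{7/4}$. The constants
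depend only on $r$ and on bounds for the local data.

Away from $H_k$, use the same logarithmic supersolution on the ball of radius
$c|\theta_k(z)|$ about $z$. It gives $u\le C-4\log|\theta_k|$. The functions
$\log|\theta_k|$ are bounded in $L^1_{\rm loc}$ and $u$ is subharmonic, so $u$
is locally bounded above, uniformly in $U$ and $k$. Let $U$ exhaust
$P\setminus H_k$ and pass to a limit. Interior elliptic estimates, on balls of
radius comparable to $|Y|$ near $H_k$, give the bounds for derivatives.
\end{proof}

Fix a smooth function $\zeta(y)\ge0$, equal to $1$ on $|y|\le1/2$ and supported
in $|y|<3/4$. Let $F_x=\{x\}\times\{|y|<1\}$. If $F_x$ is transverse to $H_0$,
define the \emph{action} of an admissible function $u$ on $F_x$ by
\[
I(u)=\fp\int_{F_x}\zeta\,\cL(u).
\]

\begin{prop}\label{prop:upper}
There is a constant $C$ with the following property. If $0<|x|<1/4$ and $F_x$
is transverse to $H_0$, then there is an admissible $u$ on $F_x$ with
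$I(u)\le C$, and $|u|\le C$ on $|y|=1/2$.
\end{prop}

\begin{proof}
Let $s_k$ be the direct image of $\zeta\fp\cL(u_k)$ under the projection to the
$x$-disc. In $\ddb s_k$, the terms containing derivatives of $\zeta$ are
uniformly bounded on $|x|<3/4$ by Lemma~\ref{lem:solve}. The remaining term is
positive by Lemma~\ref{lem:psh}. So $s_k+C|x|^2$ is subharmonic there.

By Lemma~\ref{lem:solve} the $s_k$ are uniformly bounded as distributions on
$1/2<|x|<3/4$. Hence $s_k\le C$ on $|x|<1/4$. Near the given $x$, and for large
$k$, the distribution $s_k$ is the continuous function given by the action of
$u_k$ on the fibers. Let $u$ be the limit of a subsequence of the $u_k|_{F_x}$.
The actions converge because \eqref{eq:adm} is uniform.
\end{proof}

\section{The exceptional divisor}\label{sec:divisor}

We use the standard local theory of foliations on surfaces, for which see
\cite{IY,MR}. By Seidenberg's theorem we may blow up over the origin of $P$ so
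that the foliation defined by $\theta_0$ has reduced singularities there. Let
$E=\sum m_DD$ be the divisor of $x$, and let $D_0$ be the strict transform of
$\{x=0\}$. The dual graph of $E$ is a tree. We may assume that, over the origin,
the noninvariant components of $E$ are disjoint and everywhere transverse to
the foliation. After one more blow-up at each saddle-node, the strong
separatrices of saddle-nodes are exceptional curves.

Write $\CS(D,q)$ for the Camacho--Sad index of a separatrix $D$ at $q$. At a
nondegenerate singularity the two indices are reciprocal. The singularity is a
\emph{saddle} if they are negative, and a \emph{node} if they are positive, in
which case they are irrational. The strong separatrix of a saddle-node has
index zero. For a compact invariant curve, $\sum_q\CS(D,q)=D^2$ by \cite{CS}.

Let $K$ be the closure of the lift of $H_0$. It is invariant, and $K\cap E$ is
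nonempty and lies over the origin. Let $\cT$ be the set of components of $E$
contained in $K$. They are invariant and compact.

Let $D\subset K$ be an invariant curve, and let $t$ be the logarithm of a
coordinate on a disc transverse to $D$. We say $D$ has \emph{type}
$a\in\C\setminus\{0\}$ if, for some $c\in\R$, the trace of $K$ on the disc
converges to the family of lines
\[
\{\Im(at)\in c+\pi\Z\}\qquad\text{as }\Re t\to-\infty .
\]
The convergence is in $C^\infty$, uniformly on $t$-discs of any fixed radius. The
type is defined up to sign. By holonomy it does not depend on the transversal.
A separatrix that lies in $K$ but not in $E$ has type $1$, since $H_0$ is
nonsingular.

At a saddle-node there are coordinates $(\xi,\eta)$ in which the strong
separatrix is $\{\xi=0\}$ and the foliation has sectorial first integrals
\begin{equation}\label{eq:sn}
f_j=\eta_j\,\xi^{-\mu}e^{1/(k\xi^k)},\qquad \eta_j=\eta+o(1)\text{ as }\xi\to0 .
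\end{equation}
The $2k$ sectors are bisected by the rays $\Re\xi^k=0$, and have opening
slightly less than $2\pi/k$. The level sets of $f_j$ are the sectorial leaves.
If the weak separatrix converges, we take it to be $\{\eta=0\}$, and then
$\eta_j=\eta(1+o(1))$.

\begin{lemma}\label{lem:points}
Let $q\in K\cap E$ be a singular point.
\begin{enumerate}[(i)]
\item If $q$ is nondegenerate and not a node, then both separatrices $D,D'$ lie
in $K$. If $D$ has type $a$, then $D'$ has type $-a\CS(D,q)$.
\item If $q$ is a saddle-node, then the strong separatrix lies in $K$. If it has
a type, then over each sector $K$ is empty or equal to $\{|f_j|=r_j\}$ with
$r_j>0$. In particular a convergent weak separatrix does not lie in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $D=\{\xi=0\}$, $D'=\{\eta=0\}$, and $\alpha=-1/\CS(D,q)$. If
$\alpha\notin\R$, the singularity is linearizable. Off the axes, $K$ is then the
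preimage under $\log\eta+\alpha\log\xi$ of a closed subset of
$\C/2\pi i(\Z+\alpha\Z)$, and the claims follow.

If $\alpha>0$, we may write the foliation as
$d\log\eta+\alpha(1+O(\xi\eta))\,d\log\xi=0$. Transport along radial paths in
$\xi$ gives a holomorphic first integral
\begin{equation}\label{eq:dulac}
\eta\,\xi^{\alpha}(1+o(1))\qquad\text{as }\xi\eta\to0,
\end{equation}
for $\arg\xi$ in any bounded interval. The claims follow again.

(ii) Each level set $\{f_j=c\}$ with $c\ne0$ accumulates on $\{\xi=0\}$ along
the bisecting ray. As $H_0$ is a hypersurface, $K$ contains such a level set, and so
contains the strong separatrix.

Suppose this separatrix has a type. Its holonomy preserves the trace of $K$,
and moves $t=\log\xi$ by $\pm2\pi i\xi^k(1+o(1))$. A point and its image
therefore lie on the same curve of the trace. So along the trace, the direction
of $i\xi^k$ tends to the direction of the limiting lines. This confines
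$\arg\xi$ asymptotically to a finite set. Hence the lines are horizontal, and
the trace consists of arcs tangent to distinct rays $\Re\xi^k=0$.

In the coordinate $\log f_j$ on the transversal, the holonomy is a translation
by $\pm2\pi i$. Each arc is thus periodic, and its tangent tends to the vertical
direction. So it is vertical, that is, $|f_j|$ is constant on it. The leaf
$\{f_j=0\}$ is not in $K$, since it would be isolated in $H_0$.
\end{proof}

The first part of the next proof is the chain argument used to construct
separatrices; compare \cite{CS,JCano}.

\begin{lemma}\label{lem:types}
Every $D\in\cT$ has a real type $a_D>0$. The singular points on $D$ are saddles,
or saddle-nodes whose strong separatrix is $D$. Let $n_D$ be the number of
saddles on $D$ that are not corners of $E$, and put $A=\sum_{D\in\cT}a_DD$. Then
\[
A\cdot D=-n_D\qquad(D\in\cT).
\]
If $\cT\ne\emptyset$, then some $n_D$ is positive.
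\end{lemma}

\begin{proof}
Root the tree at $D\in\cT$. From a component $D'$, starting with $D$, we may
step away from the root through any singular point $q$ with
$\Re\CS(D',q)<0$. Such a point is either nondegenerate and not a node, or a
saddle-node with weak separatrix $D'$. In both cases there is a second
separatrix $D''$ to step to, and it lies in $K$ by Lemma~\ref{lem:points}.

Suppose all curves reached are compact components of $E$. Give them weights
$t_D=1$ and $t_{D''}=-\Re\CS(D',q)\,t_{D'}>0$. The index $\CS(D'',q)$ is either
zero or $1/\CS(D',q)$, so $-\Re\CS(D'',q)\le t_{D'}/t_{D''}$. The singular points
not used in any step have indices with nonnegative real part. The index formula
now gives $\bigl(\sum t_{D'}D'\bigr)\cdot D''\geq0$ for every curve $D''$
reached. This contradicts negative definiteness of the exceptional divisor.

So some chain ends at a noncompact curve in $K$. It is not $D_0$, hence it is a
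separatrix of type $1$. Go back along the chain. By Lemma~\ref{lem:points}(ii)
no step is through a saddle-node, and by (i) every curve of the chain has a
type. Thus $D$ has a type $a_D$.

Group the curves of $\cT$ into trees connected through corners that are not
nodes. These corners are nondegenerate by Lemma~\ref{lem:points}(ii). In each
tree choose the signs so that $a_{D'}=-a_D\CS(D,q)$ at corners. At a
nondegenerate point that is neither a node nor a corner, $-a_D\CS(D,q)=\pm1$.
Saddle-nodes contribute nothing to the index formula on $D$. Multiplying that
formula by $a_D$, we find
\[
\Bigl(D^2-\sum_{\text{nodes }q}\CS(D,q)\Bigr)a_D+\sum_{D'}a_{D'}\in\Z ,
\]
where $D'$ runs over the neighbors of $D$ in its tree. The matrix of this system
is real and negative definite. Hence all $a_D$ are real.

A trace of real type has finitely many limiting directions. It cannot be
preserved by a holonomy whose linear part is an irrational rotation, so there
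are no nodes on $D$. The other nonzero indices are real, hence negative. So the
$a_D$ in a tree have the same sign, which we take to be positive. The index
formula now reads $A\cdot D=-n_D$.
\end{proof}

By the same rotation argument, no separatrix of a node lies in $K$. Nodes are
linearizable, so near a node $K$ is a finite union of sets
\begin{equation}\label{eq:node}
|\eta|=r|\xi|^\alpha,\qquad r>0,\quad\alpha>0 .
\end{equation}
Near a regular point or a saddle on $D=\{\xi=0\}\in\cT$, the definition of type
and \eqref{eq:dulac} show that $K$ is asymptotic, with all derivatives, to
\begin{equation}\label{eq:star}
\{\Im(\kappa\,\xi^{a}\eta^{a'})=0\}\qquad\text{as }\xi^a\eta^{a'}\to0 .
\end{equation}
Here $\kappa\neq0$ and $a=a_D$. At a saddle $a'$ is the type of $\{\eta=0\}$, and
at a regular point $a'=0$. Derivatives are taken in $\log\xi$, and in $\log\eta$
or $\eta$ according as $\{\eta=0\}$ is or is not a component of $E$. At all
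remaining regular points of $K\cap E$, the set $K$ is a smooth hypersurface
transverse to a noninvariant component.

Let $B_0=\sum b_DD$ be the divisor of $\theta_0$ as a section of
$\Omega^1(\log E)$, and put $a_D=0$ for $D\notin\cT$. At a corner $q=D\cap D'$
with multiplicities $m,m'$, define for a divisor $N$ with coefficients $d,d'$
along $D,D'$
\[
[N]_q=\sqrt{mm'}\,\bigl(d/m-d'/m'\bigr).
\]

\begin{lemma}\label{lem:sign}
$\displaystyle\sum_{q:\,[A]_q\neq0}\bigl([B_0]_q^2-[A]_q^2\bigr)\ge0$.
\end{lemma}

\begin{proof}
Since $E\cdot D=0$ for compact $D$, we have $\sum_q[A]_q[N]_q=-A\cdot N$ for
every $N$ supported on $E$. The sum in the lemma is therefore at least
\[
2\sum_q[A]_q[B_0-A]_q=-2A\cdot(B_0-A).
\]
For $D\in\cT$, divide $\theta_0$ by a section defining $B_0$ and take the residue
along $D$. The result is a nonzero section of $\mathcal O(-B_0)|_D$, and it
vanishes at the $n_D$ saddles that are not corners. So
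$B_0\cdot D\le-n_D=A\cdot D$. As the coefficients of $A$ are positive, we are
done.
\end{proof}

\section{Growth of the action}\label{sec:growth}

Let $x=e^{-L+i\vartheta}$ with $\vartheta$ fixed and $L\to\infty$, and write
$\gamma=H_0\cap F_x$. Constants may depend on $\vartheta$ but not on $L$.

\begin{lemma}\label{lem:shape}
For all but countably many $\vartheta$, and for large $L$, the disc $F_x$ is
transverse to $H_0$ and $\gamma$ contains an arc of Euclidean diameter at least
$e^{-CL}$. Furthermore, there are a compact smoothly bounded neighborhood
$W\subset\{|y|<1/2\}$ of $\gamma$ in $F_x$, a conformal metric on $W$, and an
admissible function $u_*$ on $W$ with the following properties. Here $d$ is the
distance to $\gamma$, and norms are those of $L^2(W)$.
\begin{enumerate}[(i)]
\item If $v=0$ on $\gamma$, then
$\|v\|+\|v/d\|+\int_{\partial W}|v|\le C\|\nabla v\|$.
\item $u_*\ge2L-C$ and $|\nabla u_*|\le C/d$ on $W$, and $|\nabla u_*|\le C$ on
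$\partial W$.
\item $\|G(u_*)\|^2=o(L)$.
\item $\fp\int_W\cL(u_*)\ge-o(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $F_x$ the metric induced by a smooth Hermitian metric on
$\Omega^1(\log E)$. We assemble $W$ from a bounded number of pieces, discarding
those that miss $\gamma$. On each piece we describe the limit of $\gamma$, and
the limit of $\theta_0$ divided by a local normalizing constant.

\textbf{Bodies.} Let $D$ be a compact component that is noninvariant or belongs
to $\cT$. Remove small discs around its corners and saddle-nodes. The nearby
part of $F_x$ converges to an unramified cover of what is left. If $D$ is
noninvariant, then $\gamma$ converges to the lift of the smooth curve $K\cap D$,
and the normalized $\theta_0$ converges to a form without zeros.

If $D\in\cT$, then by \eqref{eq:star} the curve $\gamma$ converges locally to
$\{\Im(e^{ia_D\vartheta/m_D}h)=0\}$, with $h$ holomorphic and independent of
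$\vartheta$. The normalized $\theta_0$ converges to a nonvanishing multiple of
$dh$. The zeros of $h$ lie over the saddles and are simple. So for all but
countably many $\vartheta$ the limit curve contains no critical point of $h$. In
particular it is empty if $h$ is constant.

\textbf{Necks.} Let $q=D\cap D'$ be a corner with $D\in\cT$, and let
$e=\gcd(m,m')$. Near $q$, the fiber consists of $e$ cylinders of length
$Le/(mm')+O(1)$. They have a coordinate $s=s_1+is_2$ modulo $2\pi i$, in which
$\log\xi$ and $\log\eta$ are asymptotically affine with slopes $m'/e$ and $-m/e$.
Put
\[
\alpha=(a_Dm'-a_{D'}m)/e,\qquad \beta=(b_Dm'-b_{D'}m)/e .
\]
Suppose first that $q$ is regular or a saddle. If $\alpha=0$, the monomial in
\eqref{eq:star} has almost constant argument on each cylinder. For generic
$\vartheta$ the cylinders then miss $\gamma$, provided the neighborhood of $q$ is
small. If $\alpha\ne0$, then on subcylinders of unit length, as the distance to
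the ends tends to infinity, $\gamma$ and the normalized $\theta_0$ converge to
\begin{equation}\label{eq:neck}
\{\sin(\alpha s_2+\alpha_0)=0\}\qquad\text{and}\qquad e^{\beta s}\,ds .
\end{equation}

Suppose next that $q$ is a saddle-node, so that $a_{D'}=0$ and $\alpha\ne0$. By
\eqref{eq:sn}, the equation $|f_j|=r_j$ on the fiber reads
\[
\Re\frac1{k\xi^k}=\frac L{m'}+O\bigl(\bigl|\log|\xi|\bigr|\bigr).
\]
In the variable $\Xi=L\xi^k$, this curve converges to the circle
$\Re(1/k\Xi)=1/m'$. So $\gamma$ misses $|\Xi|\ge C$, and we discard that part of
the cylinder, whose length is $O(\log L)$. As $\Xi\to0$ the arcs of $\gamma$ become
radial, and we again have the limit \eqref{eq:neck} away from the ends.

\textbf{Small circles.} Near a node, \eqref{eq:node} cuts the fiber in finitely
many almost round circles. Near a saddle-node that is not a corner, and for
generic $\vartheta$, the real part of $\xi^{-k}$ on each sheet of the fiber has a
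fixed sign and is comparable to $|\xi|^{-k}$. There $\{|f_j|=r_j\}$ is either
empty or one almost round, exponentially small circle in the coordinate
$\eta_j$. Surround each of these circles by an annulus of fixed modulus, with
its cylindrical metric. The normalized $\theta_0$ converges on it to a form
without zeros.

These pieces cover $\gamma$. Their union $W$ and the curve $\gamma$ have
uniformly bounded geometry. The boundary $\partial W$ has bounded length and
stays a fixed distance from $\gamma$, and $d$ is bounded on $W$. The Hardy,
Poincar\'e and trace inequalities on patches of unit size give (i). The
normalized $\theta_0$ is bounded below on $\gamma$, which gives transversality.
As $K$ meets $E$, there is a noninvariant component meeting $K$, or a node in
$K$, or some $n_D>0$. Each gives an arc of $\gamma$ whose Euclidean diameter is
at least a power of $|x|$.

To construct $u_*$, use on each unit patch a local model near $\gamma$, and
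$-2\log$ of the normalizing constant away from $\gamma$. Glue by a partition of
unity. The normalizing constants are $O(|x|)$, because $\theta_0$ is divisible
by $x$. So (ii) holds. Moreover $G(u_*)$ is bounded, and so is the action per
patch.

On the necks we do better. For the pair \eqref{eq:neck}, the function
\[
u=-2\beta s_1-\log\sin^2(\alpha s_2+\alpha_0)+\log(\alpha^2/2)
\]
is admissible, has $G(u)=0$, and satisfies
\[
\cL(u)=\Bigl(\beta^2-\alpha^2+\frac{2\alpha^2}{\sin^2(\alpha s_2+\alpha_0)}\Bigr)
\,i\,ds\wedge d\bar s .
\]
The finite part integral of $\sin^{-2}$ over a period vanishes. So the action per
unit length is $4\pi(\beta^2-\alpha^2)$. Away from the ends of the necks, take
$u_*$ to be a small perturbation of this function, up to the normalizing
constants. Then $G(u_*)$ is small, and the action per unit length is close to
$4\pi(\beta^2-\alpha^2)$. This gives (iii), and
\[
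\fp\int_W\cL(u_*)=4\pi L\sum_{q:\,[A]_q\ne0}\bigl([B_0]_q^2-[A]_q^2\bigr)+o(L).
\]
Now (iv) follows from Lemma~\ref{lem:sign}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fol}]
Fix $\vartheta$ as in Lemma~\ref{lem:shape}. Let $u$ be given by
Proposition~\ref{prop:upper}, and put $v=u-u_*$ on $W$. Integration by parts
gives
\begin{multline*}
\fp\int_W\cL(u)=\fp\int_W\cL(u_*)\\
+\int_W\Bigl(i\partial v\wedge\db v+2(e^v-1-v)S(u_*)-2v\,G(u_*)\Bigr)
+O\Bigl(\int_{\partial W}|v|\Bigr).
\end{multline*}
There is no boundary term on $\gamma$, by \eqref{eq:adm}. Use $e^v-1-v\ge0$ and
Lemma~\ref{lem:shape} to absorb the terms linear in $v$. Since $\cL(u)\ge0$
outside $W$, we obtain
\begin{equation}\label{eq:lower}
I(u)\ge c\int_W|\nabla v|^2+c\int_{\{|y|<1/2\}\setminus W}|\nabla u|^2-o(L).
\end{equation}

Let $\hat u=\min(u,L)$. At points of $W$ where $u<L$ we have $|v|\ge1$, and so
$|\nabla u|\le|\nabla v|+C|v|/d$. By (i), the Dirichlet energy of $\hat u$ on
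$|y|<1/2$ is at most a constant times the sum of the two integrals in
\eqref{eq:lower}. As $I(u)\le C$, this energy is $o(L)$.

But $\hat u$ is bounded on $|y|=1/2$, and equals $L$ on an arc of diameter at
least $e^{-CL}$. Such an arc has capacity at least $c/L$ relative to the disc.
So the energy of $\hat u$ is at least $cL$, a contradiction.
\end{proof}

\section{Away from the singularities}\label{sec:away}

Let $\Omega$ and $M$ be as in Theorem~\ref{thm:global}, and let $\rho$ be a
strictly plurisubharmonic defining function for $\Omega$.

\begin{lemma}\label{lem:collar}
There is a unique germ of Levi-flat hypersurface $H'$ along $M$ that contains
$M$. It is transverse to $\partial\Omega$, and $H'\cap\partial\Omega=M$.
\end{lemma}

\begin{proof}
The CR points are dense and the Levi form is nonzero there. So near a CR point
the CR orbits form a real-analytic foliation of codimension one. A real first
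integral is CR, and extends to a holomorphic function $w$ with
$M\subset\{\Im w=0\}$. Any other such function is a function of $w$. This gives
existence at CR points, and uniqueness everywhere.

At a CR singular point we use the flattening theorem of Fang--Huang~\cite{FH},
which builds on Huang--Yin~\cite{HY}. It says that a real-analytic submanifold of
codimension two in $\C^{n+1}$, $n>1$, nonminimal at its CR points, lies in a
Levi-flat hypersurface near any nondegenerate CR singular point with an elliptic
direction. Write $M$ as
\[
w=a(z,\bar z)+b(z)+\overline{c(z)}+O(3),
\]
with $a$ sesquilinear and $b,c$ holomorphic quadratic forms. By strict
pseudoconvexity, the real part of some multiple of $a$ is positive definite. So
the point is nondegenerate. As $n>1$, there is a vector $z\neq0$ with $c(z)=0$,
and it is an elliptic direction.

Suppose $\{\Im w=0\}$ is tangent to $\partial\Omega$ at $p\in M$. Then
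$\rho-t\Im w$ is critical at $p$ for some $t\in\R$, and vanishes on $M$. Its
Hessian vanishes on a complex line in $T_pM$, contradicting strict
plurisubharmonicity.
\end{proof}

Extend the Levi foliation of $H'$ to a neighborhood $U$ of $M$. Let
$\pi\colon X\to\C^{n+1}$ be the envelope of holomorphy of $U$, taken
componentwise. It is a Stein Riemann domain containing $U$, and meromorphic
functions on $U$ extend to it \cite{KS}. The slopes of the foliation therefore
extend. We obtain a foliation of $X$ whose singular set $Z$ has codimension at
least two and misses $U$. Write $Z=h^{-1}(0)$ with $h\colon X\to\C^k$
holomorphic, and write $\rho$ for $\rho\circ\pi$.

The next proof follows Rothstein's method of continuation across level
sets~\cite{Rot}.

\begin{lemma}\label{lem:sweep}
There is a compact set $K\subset X$ such that $K\setminus Z$ is dense in $K$ and
is an invariant hypersurface with boundary $M$. It agrees with
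$H'\cap\{\rho\le0\}$ near $M$, and $\rho<0$ on $K\setminus M$.
\end{lemma}

\begin{proof}
Let $\sigma=\rho+\epsilon\log|h|$. For small $\epsilon$ and a suitable $c_0<0$,
the part of $H'\cap\{\rho\le0\}$ where $\sigma>c_0$ is a collar of $M$, closed in
$\{\sigma>c_0\}$. Suppose it has been continued to a relatively compact invariant
hypersurface $H^c$ with boundary $M$, closed in $\{\sigma>c\}$. Let $q$ be a point
of its closure with $\sigma(q)=c$. Then $q\notin Z$.

We claim there is a transversal disc in $\{\sigma>c\}$ such that every point of
$\{\sigma>c\}$ near $q$ can be joined to it, within its plaque and within
$\{\sigma>c\}$. If $q$ is not critical for $\sigma$ on its plaque, follow a
direction in which $\sigma$ increases. Otherwise, since $n>1$, the real Hessian
of $\sigma$ on the plaque is positive definite on a real $2$-plane. In each nearby
parallel plane, the set $\{\sigma\le c\}$ is convex and lies inside a fixed small
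circle. Each point with $\sigma>c$ can be joined to that circle, and the claim
follows.

The plaques through the intersection of $H^c$ with this disc extend $H^c$ past
$q$. Such extensions are unique, as every plaque near $q$ reaches $\{\sigma>c\}$.
They patch to a hypersurface $H^{c'}$ with $c'<c$.

Through each point of $\overline{H^c}\setminus M$ passes a complex curve in
$\overline{H^c}$. On $\{\sigma=c\}$, take one inside the zero set of the Levi
polynomial of $\sigma$ on the plaque. Hence strictly plurisubharmonic functions on
$\overline{H^c}$ attain their maximum only on $M$. Applied to an exhaustion of
$X$, this keeps all the $H^c$ in one compact set. Applied to $\rho$, it keeps them
in $\{\rho\le0\}$. The continuation therefore proceeds to $c=-\infty$. Let $K$ be
the closure of the union.
\end{proof}

\section{The singular points}\label{sec:sing}

To apply Theorem~\ref{thm:fol} we must know that $K$ meets $Z$ in isolated points.

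\begin{lemma}\label{lem:finite}
Let $Z$ be the singular set of a codimension one foliation of a Stein threefold.
Let $K$ be a compact set that, near $Z$, is the closure of a union of leaves.
Then $K\cap Z$ is finite.
\end{lemma}

\begin{proof}
Let $\Gamma$ be an irreducible curve in $Z$. It is noncompact, and remains
connected after finitely many points are removed. So it is enough to show that the
boundary of $K\cap\Gamma$ in $\Gamma$ is finite.

We use Cano's reduction theorem~\cite{Cano}. Near any point, finitely many
blow-ups produce a normal crossings divisor and a foliation with only simple
singularities. Outside finitely many points, a simple singularity is locally the
product of a two-dimensional one with a line.

Let $q$ be a boundary point of $K\cap\Gamma$, and let $t$ be a coordinate on
$\Gamma$. Excluding finitely many $q$, we may assume that $t$ is a submersion near
the fiber over $q$ on all strata of the preimage $E$ of $\Gamma$, and on all
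singular curves. We may also assume that the singularities in this fiber are
products.

Let $\widetilde K$ be the closure of the lift of $K\setminus Z$. It meets the
fiber, and is invariant under local flows tangent to the foliation. It contains no
germ of a complex curve in $E$, centered on the fiber, on which $t$ is
nonconstant. Otherwise $q$ would be interior to $K\cap\Gamma$. Hence at each point
of $\widetilde K$ in the fiber, the foliation is regular, $E$ is a divisor, and
the plaque meets $E$ inside the fiber. The plaque meets each component of $E$
through the point in a curve, so it contains the germ of the fiber. By
connectedness, the whole fiber consists of regular points and is tangent to the
foliation.

On a component of $E$, either all the fibers are tangent to the foliation, or
only finitely many have a tangent component. Excluding finitely many more $q$, we
are in the first case. Local first integrals then restrict on $E$ to nonconstant
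functions of $t$. Over a suitable point $q'\in\Gamma$ near $q$, we can normalize
them to equal $t$ on $E$. They now patch together, and descend to a holomorphic
first integral $f$ near $q'$ with $f|_\Gamma=t$. So $df(q')\ne0$, contradicting
$q'\in Z$.
\end{proof}

\begin{prop}\label{prop:sing}
For $K$ as in Lemma~\ref{lem:sweep}, the set $K\cap Z$ is finite, and near each of
its points $K$ is of the form \eqref{eq:model}.
\end{prop}

\begin{proof}
Let $q\in K\cap Z$. We first show that $Z$ has codimension at least three at $q$.
For $n=2$ this follows from Lemma~\ref{lem:finite} and Theorem~\ref{thm:fol}.

For $n>2$, let $X'\subset X$ be the threefold defined by $n-2$ generic quadratic
polynomials vanishing at $\pi(q)$. Then $Z\cap X'$ has dimension at most one. By
the dimension count in Lemma~\ref{lem:slice}, the tangencies of $X'$ with the
leaves are isolated, and none lies on $K\setminus Z$. Lemma~\ref{lem:max}, applied
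to a surface in $X'$ that meets $Z$ only at $q$, shows that $q$ is in the closure
of $(K\setminus Z)\cap X'$. By Lemma~\ref{lem:finite} and Theorem~\ref{thm:fol},
the point $q$ is isolated in $Z\cap X'$. This proves the claim.

By Malgrange's theorem~\cite{Mal}, near $q$ the foliation is defined by $df$,
where $f$ is holomorphic, $f(q)=0$, and the critical set of $f$ is $Z$. In a Milnor
neighborhood of $q$, the fibers of $f$ with $Z$ removed are connected. So there
$K=f^{-1}(\Sigma)$ for a closed set $\Sigma\ni0$. As $K$ is a real-analytic
hypersurface at the regular points of $f^{-1}(0)$, the set $\Sigma$ is a
nonsingular real-analytic curve near $0$. Composing $f$ with a biholomorphism, we
get $K=\{\Im f=0\}$.

In particular $K$ contains the germ of $Z$ at $q$. Thus $K\cap Z$ is open in $Z$,
and is a compact analytic subset of a Stein manifold. So it is finite, and the
critical point of $f$ is isolated.
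\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
We claim that $\pi$ is injective on $K$. Since $\pi$ is locally injective, the
set of pairs of distinct points of $K$ with the same image is compact. If it is
nonempty, choose a pair at which $\rho$ is largest. The value is negative, because
$\pi$ is injective on $M$. By Proposition~\ref{prop:sing}, a complex hypersurface
contained in $K$ passes through each point of the pair. The images of the two
hypersurfaces meet in dimension at least $n-1\ge1$, contradicting the maximum
principle. So $H=\pi(K)$ has the required properties.

Any two solutions agree near $\partial\Omega$ by Lemma~\ref{lem:collar}. Let
$p_1,\dots,p_l$ be the exceptional points of both. The maximum principle for
$\rho+\sum\log|z-p_j|$ shows that, after the $p_j$ are removed, every connected
component of either solution reaches $M$. By analytic continuation the two
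solutions coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Sard's theorem there is a smaller concentric ball $\Omega$ whose boundary is
transverse to $H$. The set $M=H\cap\partial\Omega$ is nonempty by the maximum
principle. It is compact and real-analytic, and it is nonminimal at its CR points
because it lies in $H$. By the uniqueness in Theorem~\ref{thm:global},
$\overline H\cap\overline\Omega$ is the solution for $M$. Hence it is of the form
\eqref{eq:model} near the origin.
\end{proof}

\end{document}
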